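# Asymptotically Optimal Self-Testing with Random Bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Robust self-testing turns the score of a Bell experiment into a lower bound on the fidelity with which untrusted devices can produce a target state. For high-dimensional targets, the available bounds are informative only near the maximal score. We show that in high dimension almost nothing needs to be lost in this conversion. The two devices receive independent random bases, and their answers are scored by the usual classical shadow estimator of fidelity. For a maximally entangled target of dimension $d$, the best score attainable with any given state differs from its locally extractable fidelity by at most $12d^{-1/8}$. The test therefore approaches the best possible trade-off between score and fidelity at every noise level. It needs a number of rounds that does not depend on $d$, and it extends to many copies of any pure entangled state. As an application, we obtain device-independent bounds on the Schmidt number, negativity and entanglement of formation that are asymptotically exact for isotropic states.

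*Keywords:* Bell inequalities, Classical shadows, Extractability, Gaussian chaos, Self-testing.

## 1 Introduction

Many protocols require two separated devices to share a prescribed entangled state $\psi\in\mathbb C^d\otimes\mathbb C^d$. When the devices are not trusted, the quality of their actual state $\rho$ is measured by its *extractability* [3, 15],

$$
\Xi_\psi(\rho)=\max_{\Lambda_A,\Lambda_B}\ \langle\psi|(\Lambda_A\otimes\Lambda_B)(\rho)|\psi\rangle. \tag{1}
$$

The maximum is over local quantum channels with $d$-dimensional outputs, and the local dimensions of $\rho$ are arbitrary. A robust self-test bounds (1) from below using only a Bell score. Such tests underlie device-independent cryptography and the verification of quantum computation [18, 22]. The central target is the maximally entangled state $\Omega=d^{-1/2}\sum_i|ii\rangle$, which consists of $n$ EPR pairs when $d=2^n$.

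Every pure bipartite entangled state has an exact self-test [8], but much less is known in the presence of noise. Kaniewski [15] showed that the certified extractability can never exceed the straight line from the trivial fidelity at the classical bound to fidelity one at the quantum bound. He also proved a tight result for the three-qubit GHZ state and suggested high-dimensional maximally entangled states as a further target. Even for the CHSH inequality the line is not attained, since a score of $2.05$ is compatible with trivial extractability [24]. For $n$ EPR pairs, Natarajan and Vidick [20] obtained robustness independent of $n$, provided the score is close to its maximum. More recent work gives robust tests in every dimension [19] and size-independent bounds for GHZ states [6]. To our knowledge, it has remained open whether any family of tests for maximally entangled states approaches the optimal line, or even certifies such states of growing dimension at a small constant fidelity.

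We answer both questions affirmatively. Each device receives an independent random orthonormal basis of $\mathbb C^d$ and returns one of its vectors. If the returned vectors are $u$ and $v$, the score is

$$
f_\Omega(u,v)=\frac{(d+1)^2|u^\top v|^2-(d+2)}{d}. \tag{2}
$$

For trusted devices this is the classical shadow estimator [12], and its mean is the fidelity with $\Omega$. Let $S^*_\Omega(\rho)$ be the largest mean score that arbitrary devices can obtain from $\rho$. We prove that every state satisfies

$$
\Xi_\Omega(\rho)\ \le\ S^*_\Omega(\rho)\ \le\ \Xi_\Omega(\rho)+12\,d^{-1/8}. \tag{3}
$$

For example, a mean score of $0.1$ on the test for $100$ EPR pairs certifies that all $100$ pairs can be extracted with joint fidelity at least $0.097$.

Other ways of removing trust from fidelity estimation add something to the experiment. Semiquantum games use trusted quantum questions [5], and recent device-independent shadow protocols first self-test Pauli measurements [7, 17]. The test in (3) has classical questions and no calibration stage. It is also related to the large Bell violations of [4], whose classical bounds exploit the small Fourier weight of rare events. Combined with [14], those games certify a Schmidt number of order $\beta d/\log^2d$ from an isotropic state of fidelity $\beta$, but this argument does not identify the state. Arnon-Friedman and Yuen [2] certify an amount of entanglement under independent noise on each pair. That is a different regime, in which the joint fidelity is exponentially small.

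Our main technical contribution is a rounding theorem. Any device can be replaced, with little loss in score, by one that applies a quantum operation and then measures honestly, up to complex conjugation. The proof treats the answer of a device as a reweighting of a random vector. It bounds the reweighted mean of a matrix-valued quadratic form with leading constant exactly one. The matrix norms involved are those of the noncommutative Khintchine inequalities for chaos of Haagerup and Pisier [10]. Those inequalities lose constant factors, which (3) cannot afford.

Section 2 recalls the trade-off between score and extractability, and Section 3 defines the test. The main theorems appear in Section 4. Section 5 gives applications, Section 6 examines the limits of the test, and Section 7 lists what remains open. The longer proofs are in the supplementary materials.

## 2 Robust Self-Testing

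In a Bell experiment, Alice and Bob receive questions $x,y$ and return answers $a,b$ without communicating. A *strategy* consists of a state $\rho$ on $\mathcal H_A\otimes\mathcal H_B$ and POVMs $\{A_{a|x}\}$ and $\{B_{b|y}\}$. The answer probabilities are $\operatorname{tr}[\rho(A_{a|x}\otimes B_{b|y})]$. Throughout, $d\ge2$, and $\mathcal H_A,\mathcal H_B$ have arbitrary finite dimensions.

A test assigns a real score to each combination of questions and answers. We write $S$ for the mean score of a strategy and $S^*(\rho)$ for its supremum over measurements. For the target $\Omega$, the strength of the test is described by the *trade-off function*

$$
\tau(\beta)=\inf\{\Xi_\Omega(\rho):S^*(\rho)\ge\beta\}.
$$

Let $\beta_C$ and $\beta_Q$ be the largest classical and quantum scores, and suppose that $\Omega$ attains $\beta_Q$. Extractability is convex and equals $1/d$ on separable states. Mixing an optimal quantum strategy with an optimal classical one therefore gives Kaniewski's bound [15],

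$$
\tau(\beta)\le\frac1d+\Bigl(1-\frac1d\Bigr)\frac{\beta-\beta_C}{\beta_Q-\beta_C},\qquad \beta_C\le\beta\le\beta_Q. \tag{4}
$$

This is the benchmark for our results.

## 3 The Random Basis Test

We allow a general target in Schmidt form and write

$$
\psi=\sum_{i=1}^d\sqrt{\lambda_i}\,|ii\rangle,\qquad \Pi=|\psi\rangle\langle\psi|,\qquad K=d\max_i\lambda_i.
$$

The maximally entangled state is the case $K=1$.

### 3.1 Questions and Scores

Let $\nu$ be a probability distribution on orthonormal bases $x=(u_{x,1},\dots,u_{x,d})$ of $\mathbb C^d$. For a unit vector $u$, put $\hat u=(d+1)uu^*-I$.

> **Algorithm 1: Random Basis Test**
>
> **Input:** target $\psi$, distribution $\nu$, number of rounds $N$.
>
> In each round:
>
> 1. Draw $x,y\sim\nu$ independently. Send $x$ to Alice and $y$ to Bob.
> 2. Receive $a,b\in\{1,\dots,d\}$, and set $u=u_{x,a}$ and $v=u_{y,b}$.
> 3. Record $f_\psi(u,v)=\langle\psi|\hat u\otimes\hat v|\psi\rangle$.
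>
> **Output:** the average $\bar f$ of the recorded scores.

For $\psi=\Omega$ the score is (2). We make one assumption, which concerns only the verifier.

**Assumption 1 (Fourth moments).** If $x\sim\nu$ and $a$ is independent and uniform, then $u=u_{x,a}$ is a projective 4-design. That is, $\mathbb E(uu^*)^{\otimes4}$ has the same value as for a uniformly distributed unit vector.

Haar-random bases satisfy this assumption. So does a distribution supported on at most $d^8$ bases. Indeed, the matrices $d^{-1}\sum_a(u_{x,a}u_{x,a}^*)^{\otimes4}$ form a compact subset of an affine space of dimension $\binom{d+3}{4}^2-1<d^8$, and Carathéodory's theorem applies to their Haar average. The test for $n$ EPR pairs can thus be run with $8n$-bit questions and $n$-bit answers.

### 3.2 The Moment Map of a Device

From now on, $\mathbb E$ refers to $x\sim\nu$ and a *uniform* label $a$. We abbreviate $u=u_{x,a}$ and $A=A_{a|x}$. Every device satisfies

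$$
0\preceq A\preceq I,\qquad d\,\mathbb EA=I. \tag{5}
$$

Thus $dA$ is an operator-valued density, bounded by $d$, that reweights the law of $u$. The *moment map* of the device is the unital linear map

$$
\Phi_A:M_d\to B(\mathcal H_A),\qquad \Phi_A(M)=d\,\mathbb E[\operatorname{tr}(M\hat u)\,A].
$$

The mean score depends on the measurements only through these maps:

$$
S=\operatorname{tr}\bigl[\rho\,(\Phi_A\otimes\Phi_B)(\Pi)\bigr]. \tag{6}
$$

The second moments of a uniform unit vector give $d\,\mathbb E[\operatorname{tr}(M\hat u)\,uu^*]=M$. It follows that every positive unital map $\Psi$ is a moment map, namely that of the device

$$
A_{a|x}=\Psi(u_{x,a}u_{x,a}^*). \tag{7}
$$

Taking $\Psi$ to be the adjoint of a channel shows that $S_\psi^*(\rho)\ge\Xi_\psi(\rho)$. The reverse inequality is harder because a general moment map need not be positive.

### 3.3 Decomposable Maps

Bell statistics do not change under complex conjugation of the whole strategy. The natural class of honest moment maps must therefore allow transposition. A map is *decomposable* if

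$$
\Psi(M)=\Theta_1(M)+\Theta_2(M^\top)
$$

with $\Theta_1,\Theta_2$ completely positive.

Suppose that both moment maps are unital and decomposable, with components $\Theta_i$ for Alice and $\Theta_i'$ for Bob. Write $\Gamma$ for partial transposition. Since $\Pi$ is real and symmetric,

$$
(\Psi_A\otimes\Psi_B)(\Pi)=(\Theta_1\otimes\Theta_1'+\Theta_2\otimes\Theta_2')(\Pi)+(\Theta_1\otimes\Theta_2'+\Theta_2\otimes\Theta_1')(\Pi^\Gamma). \tag{8}
$$

The eigenvalues of $\Pi^\Gamma$ are the $\lambda_i$ and the numbers $\pm\sqrt{\lambda_i\lambda_j}$ for $i<j$. Hence $\Pi^\Gamma\preceq\Pi+(K/d)I$. The maps $\Theta_1+\Theta_2$ and $\Theta_1'+\Theta_2'$ are adjoints of channels, so

$$
\operatorname{tr}\bigl[\rho\,(\Psi_A\otimes\Psi_B)(\Pi)\bigr]\le\Xi_\psi(\rho)+K/d. \tag{9}
$$

It remains to replace arbitrary moment maps by decomposable ones.

## 4 Asymptotic Optimality

We replace one device at a time. For a block matrix $\mathbf Z=\sum_{i,j}e_{ij}\otimes Z_{ij}$, write $\mathbf Z^\Gamma=\sum_{i,j}e_{ji}\otimes Z_{ij}$ and $\operatorname{tr}_1\mathbf Z=\sum_iZ_{ii}$. Call $\mathbf Z$ *admissible* if it is Hermitian and

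$$
-d^{-1}I\preceq\mathbf Z\preceq I,\qquad -d^{-1}I\preceq\mathbf Z^\Gamma\preceq I,\qquad \operatorname{tr}_1(\mathbf Z^2)\preceq d^{-1}I. \tag{10}
$$

Lemma B.2 shows that $K^{-1}(\mathrm{id}\otimes\Phi)(\Pi)$ is admissible for every moment map $\Phi$. Nothing else about the second device is needed.

**Theorem 4.1 (Rounding one device).** *Suppose that Assumption 1 holds and $d\ge10^8$. Let $\rho$ be a state, let $\Phi_A$ be a moment map, and let $\mathbf Z\in M_d\otimes B(\mathcal H_B)$ be admissible. Then there is a unital decomposable map $\Psi:M_d\to B(\mathcal H_A)$ such that*

$$
\operatorname{tr}[\rho\,(\Phi_A\otimes\mathrm{id})(\mathbf Z)]\le\operatorname{tr}[\rho\,(\Psi\otimes\mathrm{id})(\mathbf Z)]+5.8\,d^{-1/8}.
$$

Two applications of this theorem, followed by (9), give the main result.

**Theorem 4.2 (Score and extractability).** *Under Assumption 1, every target $\psi$ and every state $\rho$ satisfy*

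$$
\Xi_\psi(\rho)\le S_\psi^*(\rho)\le\Xi_\psi(\rho)+12K\,d^{-1/8}.
$$

**Remark 4.3 (Optimal trade-off).** Take $\psi=\Omega$ and $1/d\le\beta\le1$. A suitable mixture of $\Omega$ and $|11\rangle$ has fidelity $\beta$, and by convexity its extractability is also $\beta$. Therefore

$$
\beta-12\,d^{-1/8}\le\tau(\beta)\le\beta.
$$

For this test $\beta_C\ge1/d$, and $\beta_Q=1$ by (B.2) below. The right side of (4) is then at most $\beta$. The test thus attains the upper bound (4) to within $12d^{-1/8}$ on the whole interval $[\beta_C,\beta_Q]$.

Theorem 4.1 is proved in Appendix A. Theorem 4.2 and the next two results are proved in Appendix B.

### 4.1 Connection to Exact Self-Testing

At the maximal score the error term disappears, so the test is a self-test in the usual sense in every dimension.

**Theorem 4.4 (Maximal score).** *Let $\psi=\Omega$ and suppose that Assumption 1 holds. If a strategy with state $\rho$ has $S=1$, then $\Xi_\Omega(\rho)=1$.*

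### 4.2 Finitely Many Rounds

The score (2) can be as large as about $d$, so dishonest devices might try to earn their mean from rare events. The next theorem excludes this. We allow the devices to have memory and to communicate between rounds. Let $\rho_j$ be their state at the start of round $j$, conditional on the past.

**Theorem 4.5 (Dimension-free sample size).** *Let $\psi=\Omega$ and suppose that Assumption 1 holds. For every strategy, the score of one round has variance at most $11$. Consequently, for $0<\alpha<1$, with probability at least $1-\alpha$,*

$$
\frac1N\sum_{j=1}^N\Xi_\Omega(\rho_j)\ \ge\ \bar f-\sqrt{\frac{11}{N\alpha}}-12\,d^{-1/8}.
$$

## 5 Applications

### 5.1 Entanglement Measures

Let $\mathrm{SN}$ denote the Schmidt number. Let $E_F$, $E_R$ and $E_D$ denote the entanglement of formation, the relative entropy of entanglement and the distillable entanglement, in bits.

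**Corollary 5.1.** *Suppose that a strategy with state $\rho$ has mean score $S$ in the test for $\Omega$, and that $F=S-12d^{-1/8}>0$. Then*

$$
\mathrm{SN}(\rho)\ge dF,\qquad \|\rho^\Gamma\|_1\ge dF,
$$

$$
E_F(\rho)\ge E_R(\rho)\ge F\log_2d-1,\qquad E_D(\rho)\ge(2F-1)\log_2d-1.
$$

*Proof.* Local channels increase none of these quantities. By Theorem 4.2 it is enough to treat a state $\sigma$ on $\mathbb C^d\otimes\mathbb C^d$ with $\operatorname{tr}(\sigma\Pi)\ge F$.

A state of Schmidt number $r$ has fidelity at most $r/d$ with $\Omega$ [23]. Also, $\operatorname{tr}(\sigma\Pi)=\operatorname{tr}(\sigma^\Gamma\Pi^\Gamma)\le\|\sigma^\Gamma\|_1/d$. The bound on $E_R$ follows from data processing under the measurement $\{\Pi,I-\Pi\}$, and $E_F\ge E_R$ holds in general [25]. Finally, twirling $\sigma$ gives a state with maximally mixed marginals and entropy at most $1+2(1-F)\log_2d$. The hashing inequality [9] bounds $E_D$ below by the marginal entropy minus the joint entropy. ∎

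The isotropic state of fidelity $\beta\ge1/d$ has Schmidt number $\lceil d\beta\rceil$ [23] and satisfies $\|\rho^\Gamma\|_1=d\beta$ [26]. It has $E_F\le\beta\log_2d$, because it is a mixture of a separable state and $\Omega$, the latter with weight at most $\beta$. Honest devices score $\beta$ on it. For fixed $\beta>0$ and $d\to\infty$, the test therefore certifies a $1-o(1)$ fraction of its Schmidt number, its negativity, $E_R$ and $E_F$. Some states do not allow device-independent certification of their exact Schmidt number [11]. For these isotropic states, any such loss is of lower order.

### 5.2 Many Copies of an Arbitrary Pure State

**Corollary 5.2.** *For every bipartite pure entangled state $\phi$, there are Bell tests with optimal scores $S_n^*$ such that*

$$
\sup_\rho\bigl|S_n^*(\rho)-\Xi_{\phi^{\otimes n}}(\rho)\bigr|\longrightarrow0.
$$

*Proof.* Let $h>0$ be the entanglement entropy of $\phi$. Keep those Schmidt weights $\lambda$ of $\phi^{\otimes n}$ for which $|\log_2\lambda+nh|\le n^{2/3}$, and normalize to obtain $\psi_n$. By Chebyshev's inequality the retained weight tends to one. Hence $\Xi_{\psi_n}-\Xi_{\phi^{\otimes n}}\to0$ uniformly in $\rho$. The state $\psi_n$ has Schmidt rank $d_n=2^{nh+o(n)}$ and $K_n=2^{o(n)}$. Thus $K_nd_n^{-1/8}\to0$, and Theorem 4.2 applies to the test for $\psi_n$. ∎

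## 6 Limits of the Test

Both examples below use the target $\Omega$ and deterministic devices, whose extractability is $1/d$.

### 6.1 Second Moments Are Not Enough

With trusted devices, a 2-design already makes (2) unbiased. Without trust it can fail completely. Let $d$ be an odd prime. Take $\nu$ uniform on the computational basis and the $d$ bases

$$
u_{m,a}=d^{-1/2}\bigl(e^{2\pi\mathrm i(mk^2+ak)/d}\bigr)_{k\in\mathbb Z_d},\qquad m,a\in\mathbb Z_d.
$$

These $d+1$ bases are mutually unbiased and form a 2-design [16]. Suppose that both devices always answer $a=0$. The set of returned vectors is closed under conjugation. So $|u^\top v|^2$ equals $1$ with probability $1/(d+1)$, and equals $1/d$ otherwise. Its mean is $2/(d+1)$, and (2) gives $S=1$.

### 6.2 An Error Term Is Necessary

Let $\nu$ be the Haar distribution. Suppose that each device returns the basis vector whose first coordinate is largest in modulus, a rule used in the local models of [1, 28]. The squared moduli of the $d$ first coordinates are $\mathrm{Dirichlet}(1,\dots,1)$. Their maximum has mean $h_d/d$, where $h_d=\sum_{k\le d}1/k$. By symmetry, the mean of $\hat u$ for the returned vector is

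$$
\frac Id+\frac{(d+1)(h_d-1)}{d-1}\Bigl(e_{11}-\frac Id\Bigr).
$$

It follows that

$$
S=\frac1{d^2}+\frac{(d+1)^2(h_d-1)^2}{d^2(d-1)}\ge\frac{(h_d-1)^2}{d}.
$$

The error in (3) therefore cannot be of smaller order than $(\log d)^2/d$.

## 7 Discussion

In high dimension, fidelity estimation with random bases remains valid when the measurements are not trusted, provided fidelity is understood up to local channels. This gives self-tests with an asymptotically optimal trade-off at all noise levels and a sample size independent of the dimension.

Several questions remain. The worst-case error for Haar-random bases lies between the orders $(\log d)^2/d$ and $d^{-1/8}$, and we have not determined it. Our bound is nontrivial only from $29$ EPR pairs onward, so sharper constants would matter for experiments. We use exact 4-designs and do not analyze their circuit complexity. Finally, the robust statement certifies the state but not the measurements, and its extraction channels may depend on the state.

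# SUPPLEMENTARY MATERIALS

## A Proof of the Rounding Theorem

Section A.1 introduces a vector with Gaussian moments and the reweighted expectation defined by a device. Section A.2 proves two moment bounds. In Section A.3, the first controls the small eigenvalues of $\mathbf Z$ and $\mathbf Z^\Gamma$, and the second controls the large ones.

### A.1 Notation

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. For block matrices, define

$$
\|\mathbf M\|_c=\|\operatorname{tr}_1(\mathbf M^*\mathbf M)\|^{1/2}=\sup_{|\xi|=1}\Bigl(\sum_{i,j}|M_{ij}\xi|^2\Bigr)^{1/2}.
$$

This is a norm, and $\|\mathbf M^\Gamma\|_c=\|\mathbf M\|_c$. The maps $M\mapsto\operatorname{tr}(M)I\pm M^\top$ are completely positive, since their Choi matrices are $I\pm\mathrm{SWAP}$. Therefore

$$
\mathbf P\succeq0\quad\Longrightarrow\quad\|\mathbf P^\Gamma\|\le\|\operatorname{tr}_1\mathbf P\|. \tag{A.1}
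$$

**Gaussian moments.** Let $r^2\sim\mathrm{Gamma}(d,1)$ and let $\theta$ be uniform on $[0,2\pi)$, independently of each other and of $(x,a)$. Put

$$
g=re^{\mathrm i\theta}u.
$$

If $u$ were uniform, $g$ would be a standard complex Gaussian vector. Under Assumption 1, all moments of $g$ of total degree at most eight are still Gaussian. Monomials with unequal degrees in $g$ and $\bar g$ have mean zero because of $\theta$, and the others are determined by the design. Every unweighted moment computed below has degree at most eight.

Let $\gamma_1,\dots,\gamma_{2d}$ be the real and imaginary parts of the coordinates of $\sqrt2\,g$. We use three standard facts about Wick products [13, Chapter 3]. Wick products of different degrees are orthogonal. The variables ${:}\bar g_ig_j{:}=\bar g_ig_j-\delta_{ij}$ are orthonormal. For vector coefficients $w$,

$$
\mathbb E\Bigl|\sum{:}\gamma_{k_1}\cdots\gamma_{k_q}{:}\,w_{k_1\dots k_q}\Bigr|^2\le q!\sum|w_{k_1\dots k_q}|^2,\qquad
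\mathbb E\Bigl|\sum{:}\bar g_ig_j\bar g_kg_l{:}\,w_{ijkl}\Bigr|^2\le4\sum|w_{ijkl}|^2. \tag{A.2}
$$

We need the first inequality only for $q\le3$. For a block matrix $\mathbf M$, set

$$
M(g)=\sum_{i,j}(\bar g_ig_j-\delta_{ij})M_{ij}.
$$

**Reweighted expectations.** Fix Alice's measurements. Let $V$ be a linear map from a finite-dimensional space into $\mathcal H_A$ with $\|V\|_2=1$. For a matrix $F$ whose entries are polynomials in $g$ and $\bar g$, define

$$
L_V(F)=d\,\mathbb E\operatorname{tr}(A^\top VFV^*).
$$

By (5), this linear functional satisfies

$$
L_V(I)=1,\qquad 0\le L_V(F)\le d\,\|\mathbb EF\|\quad\text{whenever }F\succeq0\text{ pointwise}. \tag{A.3}
$$

Positivity implies that $|F|_L=L_V(FF^*)^{1/2}$ is a seminorm on rectangular matrices. Comparing with tangent lines gives $L_V(F)^2\le L_V(F^2)$ for Hermitian $F$, and $L_V(F)^3\le L_V(F^3)$ for $F\succeq0$.

### A.2 Auxiliary Lemmas for Theorem 4.1

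**Lemma A.1 (Small eigenvalues).** *Let $\mathbf R$ be Hermitian, with $\|\mathbf R\|\le b$, $\|\mathbf R^\Gamma\|\le b$ and $\|\mathbf R\|_c\le\sigma$. Then, for every $V$ as above,*

$$
L_V(R(g))\le\bigl[d\,(4b^2\sigma^2+5\sigma^4)\bigr]^{1/4}.
$$

*Proof.* Wick's formula gives

$$
\begin{aligned}
R(g)^2={}&\sum_{i,j,k,l}{:}\bar g_ig_j\bar g_kg_l{:}\,R_{ij}R_{kl}+\sum_{i,l}{:}\bar g_ig_l{:}\sum_jR_{ij}R_{jl}\\
&+\sum_{k,j}{:}\bar g_kg_j{:}\sum_iR_{ij}R_{ki}+\sum_{i,j}R_{ij}R_{ji}.
\end{aligned}
$$

Apply both sides to a unit vector $\xi$. By (A.2), the first term has second moment at most $4\sum|R_{ij}R_{kl}\xi|^2\le4\sigma^4$.

For fixed $l$, the coefficients of the second term are obtained by applying $\mathbf R$ to the column $(R_{jl}\xi)_j$. That term therefore has second moment at most $b^2\sigma^2$. For fixed $k$, the coefficients of the third term are obtained by applying $\mathbf R^\Gamma$ to $(R_{ki}\xi)_i$, which gives the same bound. The last term has norm at most $\sigma^2$.

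Different degrees are orthogonal, so

$$
\langle\xi,\mathbb E[R(g)^4]\xi\rangle=\mathbb E|R(g)^2\xi|^2\le4\sigma^4+(2b\sigma)^2+\sigma^4.
$$

Now use $L_V(R(g))^4\le L_V(R(g)^4)$ and (A.3). ∎

**Lemma A.2 (Large eigenvalues).** *Let $C=\sum_k\gamma_kC_k$ for rectangular matrices $C_k$ such that*

$$
D:=\sum_kC_k^*C_k\preceq I,\qquad \Sigma:=\sum_kC_kC_k^*\preceq sI,\qquad \frac1d\le s\le\frac12.
$$

*Then $L_V(CC^*)\le1+5\sqrt d\,s$ for every $V$ as above.*

*Proof.* Put $m=L_V(CC^*)$. Wick's formula gives

$$
CC^*C=CD+\Sigma C+G+H,
$$

where

$$
G=\sum_{j,k,l}{:}\gamma_j\gamma_k\gamma_l{:}\,C_jC_k^*C_l,\qquad H=\sum_k\gamma_kH_k,\qquad H_k=\sum_jC_jC_k^*C_j.
$$

We estimate each term in the seminorm $|\cdot|_L$. First,

$$
|CC^*C|_L=L_V\bigl((CC^*)^3\bigr)^{1/2}\ge m^{3/2},\qquad |CD|_L\le m^{1/2}.
$$

Next, $\mathbb E[\Sigma CC^*\Sigma]=\Sigma^3$, so (A.3) gives $|\Sigma C|_L^2\le ds^3\le ds^2/2$. By (A.2),

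$$
\mathbb E[GG^*]\preceq6\sum_{j,k,l}C_jC_k^*C_lC_l^*C_kC_j^*\preceq6s^2I,
$$

where we sum over $l$, then $k$, then $j$. Hence $|G|_L^2\le6ds^2$.

For $H$ we use the inequality $|\sum_jT_jw_j|^2\le\|\sum_jT_jT_j^*\|\sum_j|w_j|^2$. For unit vectors $\xi$ and $\eta$, it yields

$$
\sum_k|H_k^*\xi|^2\le\sum_{j,k}|C_kC_j^*\xi|^2\le s,\qquad
\sum_k|H_k\eta|^2\le s\sum_{j,k}|C_k^*C_j\eta|^2\le s^2.
$$

Thus $\mathbb E[HH^*]\preceq sI$. The centered matrix $U=HH^*-\mathbb E[HH^*]=\sum_{j,k}{:}\gamma_j\gamma_k{:}\,H_jH_k^*$ satisfies

$$
\mathbb E[U^2]\preceq2\sum_{j,k}H_jH_k^*H_kH_j^*\preceq2s^3I.
$$

Since $ds\ge1$, we obtain

$$
|H|_L^2\le s+L_V(U^2)^{1/2}\le s+\sqrt{2ds^3}\le(1+\sqrt2)\,ds^2.
$$

The triangle inequality now gives

$$
m^{3/2}\le m^{1/2}+\Bigl(\sqrt{1/2}+\sqrt6+\sqrt{1+\sqrt2}\Bigr)\sqrt d\,s\le m^{1/2}+5\sqrt d\,s.
$$

If $m>1$, then $m-1\le m^{1/2}(m-1)\le5\sqrt d\,s$. If $m\le1$, the claim is immediate. ∎

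### A.3 Proof of Theorem 4.1

Put $t=d^{-1/8}\le1/10$.

**Step 1: The score as a reweighted expectation.** Purify $\rho$, give the purifying system to Bob, and tensor $\mathbf Z$ with the identity on that system. This preserves admissibility and does not change Alice's space. Write the pure state as $\sum_{k,l}\overline{V_{kl}}\,|kl\rangle$. Then $\|V\|_2=1$ and

$$
\operatorname{tr}[\rho(M\otimes F)]=\operatorname{tr}(M^\top VFV^*).
$$

Since $\mathbb Er^2=d$,

$$
\operatorname{tr}(e_{ij}\hat u)=(d+1)\bar u_iu_j-\delta_{ij}=\frac{d+1}{d}\,\mathbb E[\bar g_ig_j-\delta_{ij}\mid x,a]+\frac{\delta_{ij}}d.
$$

Also $\|\operatorname{tr}_1\mathbf Z\|\le\sqrt d\,\|\mathbf Z\|_c\le1$ by Cauchy–Schwarz. Therefore

$$
\operatorname{tr}[\rho(\Phi_A\otimes\mathrm{id})(\mathbf Z)]\le\frac{d+1}d\,L_V(Z(g))+\frac1d. \tag{A.4}
$$

**Step 2: Splitting the spectrum.** Define

$$
\mathbf P=(\mathbf Z-t^2I)_+,\qquad \mathbf Q=(\mathbf Z^\Gamma-t^2I)_+,\qquad \mathbf R=\mathbf Z-\mathbf P-\mathbf Q^\Gamma.
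$$

For $z\ge-1/d$ we have $(z-t^2)_+\le z+1/d$ and $(z-t^2)_+\le z^2/(4t^2)$. Admissibility gives

$$
\mathbf P\preceq\mathbf Z+\frac Id,\qquad \mathbf Q\preceq\mathbf Z^\Gamma+\frac Id,\qquad \operatorname{tr}_1\mathbf P\preceq\frac{t^6}4I,\qquad \operatorname{tr}_1\mathbf Q\preceq\frac{t^6}4I. \tag{A.5}
$$

With minima understood by functional calculus,

$$
\mathbf R=\min(\mathbf Z,t^2)-\mathbf Q^\Gamma,\qquad \mathbf R^\Gamma=\min(\mathbf Z^\Gamma,t^2)-\mathbf P^\Gamma.
$$

By (A.1) and $1/d\le t^2$, both matrices have operator norm at most $t^2+t^6/4$. Moreover, $\min(\mathbf Z,t^2)^2\preceq\mathbf Z^2$ and $\mathbf Q^2\preceq(\mathbf Z^\Gamma)^2$, so $\|\mathbf R\|_c\le2/\sqrt d$. Lemma A.1 gives

$$
L_V(R(g))\le2t\bigl[(1+t^4/4)^2+5t^4\bigr]^{1/4}\le2.01\,t.
$$

Now set

$$
W=(g^*\otimes I)\mathbf P(g\otimes I)+(g^\top\otimes I)\mathbf Q(\bar g\otimes I)\succeq0.
$$

Then $Z(g)=R(g)+W-\mathbb EW\preceq R(g)+W$, and so

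$$
L_V(Z(g))\le L_V(W)+2.01\,t. \tag{A.6}
$$

**Step 3: The best decomposable map.** Let $\omega$ be the maximum of $\operatorname{tr}[\rho(\Psi\otimes\mathrm{id})(\mathbf Z)]$ over unital decomposable maps $\Psi$. Put $\mathbf Z_V=(I\otimes V)\mathbf Z(I\otimes V^*)$. Let $\mathbf X_1,\mathbf X_2$ be the full transposes of the Choi matrices of the two components of $\Psi$. In these variables,

$$
\omega=\max\bigl\{\operatorname{tr}(\mathbf X_1\mathbf Z_V)+\operatorname{tr}(\mathbf X_2\mathbf Z_V^\Gamma):\ \mathbf X_1,\mathbf X_2\succeq0,\ \operatorname{tr}_1(\mathbf X_1+\mathbf X_2)=I\bigr\}.
$$

This program and its dual are strictly feasible. Semidefinite programming duality [27, Chapter 1] gives

$$
\omega=\inf\bigl\{\operatorname{tr}Y_0:\ I\otimes Y_0\succ\mathbf Z_V,\ I\otimes Y_0\succ\mathbf Z_V^\Gamma\bigr\}. \tag{A.7}
$$

Taking $Y_0=VV^*+\varepsilon I$ and letting $\varepsilon\downarrow0$ shows that $\omega\le1$.

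**Step 4: Rescaling by a dual solution.** Fix $Y_0$ feasible in (A.7), and put $Y=Y_0+(d^{-1}+t)VV^*$. By (A.5),

$$
I\otimes(Y-tVV^*)\succ(I\otimes V)\mathbf P(I\otimes V^*)\succeq0,
$$

and the same holds with $\mathbf Q$ in place of $\mathbf P$. In particular, $Y$ is positive definite, and $T=Y^{-1/2}V$ satisfies $TT^*\preceq t^{-1}I$. The matrices

$$
\widetilde{\mathbf P}=(I\otimes T)\mathbf P(I\otimes T^*),\qquad \widetilde{\mathbf Q}=(I\otimes T)\mathbf Q(I\otimes T^*)
$$

both lie between $0$ and $I$.

We have $TWT^*=CC^*$ for the block row

$$
C=\Bigl[\,(g^*\otimes I)\widetilde{\mathbf P}^{1/2}\quad (g^\top\otimes I)\widetilde{\mathbf Q}^{1/2}\,\Bigr],
$$

which is linear in $\gamma_1,\dots,\gamma_{2d}$. Since $\mathbb E[gg^*]=I$ and $\mathbb E[gg^\top]=0$,

$$
\mathbb E[C^*C]=\operatorname{diag}(\widetilde{\mathbf P},\widetilde{\mathbf Q})\preceq I,\qquad
\mathbb E[CC^*]=T\operatorname{tr}_1(\mathbf P+\mathbf Q)\,T^*\preceq\frac{t^5}2I.
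$$

Apply Lemma A.2 with $s=t^5/2$ and $V'=Y^{1/2}/\sqrt{\operatorname{tr}Y}$. Here $5\sqrt d\,s=2.5t$, so

$$
L_V(W)=\operatorname{tr}(Y)\,L_{V'}(CC^*)\le(\operatorname{tr}Y_0+t^8+t)(1+2.5t).
$$

Take the infimum over $Y_0$. Using $\omega\le1$ and $t\le1/10$, we get $L_V(W)\le\omega+3.76\,t$. Together with (A.4) and (A.6), this gives

$$
\operatorname{tr}[\rho(\Phi_A\otimes\mathrm{id})(\mathbf Z)]\le\frac{d+1}d(\omega+5.77\,t)+\frac1d\le\omega+5.8\,t.\qquad∎
$$

## B Proofs of the Self-Testing Theorems

### B.1 Auxiliary Lemmas

**Lemma B.1 (Bessel inequality for a device).** *Let $p_k$ be finitely many real functions of $u$ with mean zero. Suppose that $\mathbb E(\sum_kc_kp_k)^2\le\kappa\sum_kc_k^2$ for all real $c_k$. Then*

$$
\sum_k\bigl(d\,\mathbb E[p_kA]\bigr)^2\preceq\kappa(d-1)I.
$$

*Proof.* For a unit vector $\xi$, put $w=(dA-I)\xi$. Then $d\,\mathbb E[p_kA]\xi=\mathbb E[p_kw]$. The map $c\mapsto\sum_kc_kp_k$ has norm at most $\sqrt\kappa$, and so does its adjoint. Apply the adjoint to each coordinate of $w$, and then use $A^2\preceq A$:

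$$
\sum_k|\mathbb E[p_kw]|^2\le\kappa\,\mathbb E|w|^2=\kappa\,\langle\xi,(d^2\,\mathbb E[A^2]-I)\xi\rangle\le\kappa(d-1).\qquad∎ \tag{B.1}
$$

**Lemma B.2 (Admissibility).** *Every moment map $\Phi$ satisfies $\sum_{i,j}\Phi(e_{ij})\Phi(e_{ji})\preceq dI$. Moreover, $K^{-1}(\mathrm{id}\otimes\Phi)(\Pi)$ is admissible.*

*Proof.* Let $O_0=I/\sqrt d,\,O_1,\dots,O_{d^2-1}$ be an orthonormal basis of the Hermitian matrices. For $k\ge1$, the functions

$$
p_k=\operatorname{tr}(O_k\hat u)=(d+1)u^*O_ku
$$

have mean zero and satisfy $\mathbb E[p_kp_l]=\delta_{kl}(d+1)/d$. Lemma B.1 gives

$$
\sum_{i,j}\Phi(e_{ij})\Phi(e_{ji})=\sum_{k\ge0}\Phi(O_k)^2\preceq\Bigl(\frac1d+\frac{d^2-1}d\Bigr)I=dI.
$$

The Choi matrix of $\Phi$ is $\mathbf J=d\,\mathbb E[\hat u^\top\otimes A]$, and $\mathbf J^\Gamma=d\,\mathbb E[\hat u\otimes A]$. Both lie between $-I$ and $dI$, because $\hat u$ does. Let $\Delta=\operatorname{diag}(\sqrt{\lambda_i})\otimes I$, so that $\Delta^2\preceq(K/d)I$. The matrix in the lemma is $\mathbf Z=K^{-1}\Delta\mathbf J\Delta$, and $\mathbf Z^\Gamma=K^{-1}\Delta\mathbf J^\Gamma\Delta$. This proves the first two conditions in (10). Finally,

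$$
\operatorname{tr}_1(\mathbf Z^2)=K^{-2}\sum_{i,j}\lambda_i\lambda_j\,\Phi(e_{ij})\Phi(e_{ij})^*\preceq d^{-1}I.\qquad∎
$$

### B.2 Proof of Theorem 4.2

The lower bound was shown in Section 3.2. Let $\rho_A,\rho_B$ be the marginals of $\rho$. Expanding (6) and applying Cauchy–Schwarz to each term gives

$$
S\le\frac K{2d}\sum_{i,j}\Bigl(\operatorname{tr}[\rho_A\Phi_A(e_{ij})\Phi_A(e_{ji})]+\operatorname{tr}[\rho_B\Phi_B(e_{ji})\Phi_B(e_{ij})]\Bigr)\le K, \tag{B.2}
$$

where the last step is Lemma B.2. If $d<10^8$, then $12d^{-1/8}>1$, and (B.2) already proves the upper bound.

Let $d\ge10^8$. Apply Theorem 4.1 to $\mathbf Z=K^{-1}(\mathrm{id}\otimes\Phi_B)(\Pi)$. It replaces $\Phi_A$ by a unital decomposable map $\Psi_A$ and lowers the score by at most $5.8Kd^{-1/8}$.

By (7), $\Psi_A$ is itself a moment map, so Lemma B.2 applies to it. The target is symmetric under exchange of the parties. We may therefore apply Theorem 4.1 with their roles reversed, replacing $\Phi_B$ by a unital decomposable map $\Psi_B$ at the same cost. Then (9) gives

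$$
S\le\Xi_\psi(\rho)+\frac Kd+11.6\,Kd^{-1/8}\le\Xi_\psi(\rho)+12\,Kd^{-1/8}.\qquad∎
$$

### B.3 Proof of Theorem 4.4

Compress the measurements to the supports of $\rho_A$ and $\rho_B$. This changes neither the score nor the extractability, and it makes both marginals invertible. Since $S=K=1$, equality holds in (B.2). Hence $\sum_{i,j}\Phi_A(e_{ij})\Phi_A(e_{ji})=dI$.

For the orthogonal functions $p_k$ of Lemma B.2, both inequalities in (B.1) are then equalities for every $\xi$. Equality in the second shows that $A^2=A$ almost surely. Equality in the first shows that $dA-I$ equals its orthogonal expansion in the $p_k$:

$$
dA-I=\frac d{d+1}\sum_{k\ge1}p_k\,\Phi_A(O_k)=d\,\Phi_A(uu^*)-I.
$$

It follows that $\|\Phi_A(uu^*)^2-\Phi_A(uu^*)\|_2^2$ has mean zero. This is a nonnegative polynomial of degree at most four in $uu^*$. By Assumption 1 its mean over the whole sphere is also zero, so it vanishes for every unit vector.

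Thus $\Phi_A$ sends the rank-one projections of any orthonormal basis to projections that sum to $I$. Such projections are mutually orthogonal, so $\Phi_A(M^2)=\Phi_A(M)^2$ for every Hermitian $M$. A linear map between matrix algebras that preserves adjoints and squares of Hermitian matrices is the sum of a $*$-homomorphism and a $*$-antihomomorphism [21]. Therefore $\Phi_A$ is decomposable, and so is $\Phi_B$.

In the notation of (8), let $w_{ij}=\operatorname{tr}[\rho(\Theta_i(I)\otimes\Theta_j'(I))]$. These numbers are nonnegative and sum to one, and (8) gives

$$
1=S\le w_{11}+w_{22}+\frac{w_{12}+w_{21}}d.
$$

Hence $w_{12}=w_{21}=0$, and the terms containing $\Pi^\Gamma$ contribute nothing. The channels with adjoints $\Theta_1+\Theta_2$ and $\Theta_1'+\Theta_2'$ then attain fidelity one. ∎

### B.4 Proof of Theorem 4.5

Let $\Pi_s$ be the projection onto the symmetric subspace of $\mathbb C^d\otimes\mathbb C^d$. For a Hermitian $M$ supported on that subspace, put $q_M(u)=\operatorname{tr}[M(uu^*)^{\otimes2}]$. By Assumption 1, $\mathbb E(uu^*)^{\otimes4}$ is the sum of the $24$ permutation operators divided by $d(d+1)(d+2)(d+3)$. Group the permutations by the number of elements of $\{1,2\}$ that they send into $\{3,4\}$. This gives

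$$
\mathbb E[q_M^2]=\frac{4(\operatorname{tr}M)^2+16\|\operatorname{tr}_1M\|_2^2+4\|M\|_2^2}{d(d+1)(d+2)(d+3)}.
$$

Suppose that $\operatorname{tr}M=0$, and put $X=\operatorname{tr}_1M$. Then $\|X\|_2^2=\operatorname{tr}[M\,\Pi_s(I\otimes X)\Pi_s]$, and

$$
\|\Pi_s(I\otimes X)\Pi_s\|_2^2=\tfrac14\operatorname{tr}\bigl[\Pi_s(X\otimes I+I\otimes X)^2\bigr]=\tfrac{d+2}4\|X\|_2^2.
$$

Cauchy–Schwarz yields $\|X\|_2^2\le\frac{d+2}4\|M\|_2^2$. Therefore

$$
\mathbb E[q_M]=0,\qquad \mathbb E[q_M^2]\le\kappa\|M\|_2^2,\qquad \kappa=\frac4{d(d+1)(d+2)}.
$$

Choose an orthonormal basis $M_k$ of these traceless Hermitian matrices. Then

$$
|u^\top v|^4=\frac2{d(d+1)}+\sum_kq_{M_k}(\bar u)\,q_{M_k}(v).
$$

The vector $\bar u$ is also a 4-design, so Lemma B.1 applies on both sides. The Hermitian operators $E_k=d\,\mathbb E[q_{M_k}(\bar u)A]$ and $E_k'=d\,\mathbb E[q_{M_k}(v)B]$ satisfy $2E_k\otimes E_k'\preceq E_k^2\otimes I+I\otimes E_k'^2$. Under the actual distribution of the answers, the mean of $|u^\top v|^4$ is thus

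$$
\frac2{d(d+1)}+\sum_k\operatorname{tr}[\rho(E_k\otimes E_k')]\le\frac2{d(d+1)}+\kappa(d-1)=\frac6{(d+1)(d+2)}.
$$

By (2), the variance of the score is at most

$$
\frac{6(d+1)^3}{d^2(d+2)}\le11\qquad(d\ge2).
$$

Finally, let $f_j$ be the score in round $j$ and let $S_j$ be its mean given the past. The variables $f_j-S_j$ are martingale differences with variance at most $11$. By Chebyshev's inequality,

$$
\frac1N\sum_{j=1}^NS_j\ge\bar f-\sqrt{\frac{11}{N\alpha}}
$$

with probability at least $1-\alpha$. Theorem 4.2 gives $S_j\le\Xi_\Omega(\rho_j)+12d^{-1/8}$ in every round, which completes the proof. ∎
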